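# Boundary measurements determine a nonlinear elliptic equation up to a contact transformation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the Calderón problem for general smooth scalar second order elliptic equations F(x,u,Du,D²u)=0 in dimension n≥3, near a nondegenerate solution. Measurements on any open boundary patch determine the equation up to a contact transformation. As consequences, we settle the smooth case of the Sun–Uhlmann problem for quasilinear anisotropic conductivities and show that areas of minimal hypersurfaces determine a smooth ambient metric. The proof combines over-differentiation with a uniqueness theorem for linear operators whose metric, drift and potential are all unknown.

## 1. Results

Let $M$ be a compact connected manifold with boundary, of dimension $n\ge3$. Let $\Gamma\subset\partial M$ be nonempty and open, and put $M^\Gamma=M^\circ\cup\Gamma$. All coefficients are real and $C^\infty$. We write $j^ku$ for the $k$-jet of $u$. A linear second order operator is *admissible* if its principal coefficient matrix is positive definite and its Dirichlet kernel is trivial.

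Consider an equation $F(j^2u)=0$ with a smooth solution $u^0$ at which the linearization is admissible. For $f\in C_c^\infty(\Gamma)$ small in $C^{2,1/2}$, there is a unique nearby solution $u(f)$ with boundary value $u^0+f$. It is smooth in $(x,f)$ when $f$ ranges over a finite-dimensional space. We measure
$$\Lambda f=\mathcal B(j^1u(f))|_\Gamma .$$
Here $\mathcal B(x,u,p)$ is smooth, and $\partial_p\mathcal B$ points strictly outward along $j^1u^0|_{\partial M}$. Normal derivatives and conormal fluxes are examples.

A *contact transformation* is a diffeomorphism between open sets of 1-jets that preserves $du-p\,dx$ up to a factor.

**Theorem A.** Let $(F_j,\mathcal B_j,u_j^0)$, $j=1,2$, be as above. Suppose $u_1^0=u_2^0$ on $\Gamma$ and $\Lambda_1f=\Lambda_2f$ for all small $f$. Then there is a contact transformation $\Psi$ between neighborhoods of $j^1u_1^0(M^\Gamma)$ and $j^1u_2^0(M^\Gamma)$, mapping the first graph onto the second, such that:

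1. The induced map of 2-jets takes $\{F_1=0\}$ onto $\{F_2=0\}$ near the background solutions.
2. Over $\Gamma$, the map $\Psi$ preserves $x$, $u$ and the tangential part of $p$, and $\mathcal B_2\circ\Psi=\mathcal B_1$.
3. There are diffeomorphisms $\Phi_f$ of $M^\Gamma$, equal to the identity on $\Gamma$, with $\Psi(j^1u_1(f)(x))=j^1u_2(f)(\Phi_fx)$ for $(x,f)$ near $M^\Gamma\times\{0\}$.
4. If both equations are quasilinear, $\Psi$ is induced by a diffeomorphism $\psi(x,u)$ between neighborhoods of the graphs of $u_1^0$ and $u_2^0$.

When $\Gamma=\partial M$, any $\Psi$ satisfying 1 and 2 preserves the measurements, so the conclusion is optimal. The linear input is the following theorem.

**Theorem B.** Let $P_1,P_2$ be admissible. Let $\mathcal B_j=Z_j+\beta_j$, where the vector fields $Z_j$ point strictly outward. Let $v_j^f$ solve $P_jv=0$ with boundary value $f$. Suppose $\mathcal B_1v_1^f=\mathcal B_2v_2^f$ on $\Gamma$ for all $f\in C_c^\infty(\Gamma)$. Then there are a unique diffeomorphism $\Phi$ of $M^\Gamma$ and a unique smooth $c>0$, with $\Phi=\mathrm{id}$ and $c=1$ on $\Gamma$, such that
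$$v_2^f\circ\Phi=c\,v_1^f\qquad\text{for all }f.\tag{1}$$
Moreover, $(P_2w)\circ\Phi=c'P_1(c^{-1}w\circ\Phi)$ for some smooth $c'>0$.

**Corollary C (quasilinear conductivities).** Let $M\subset\mathbb R^n$, and let $A_j(x,t)$ be smooth symmetric positive definite matrices on $M\times\mathbb R$. Suppose the equations $\operatorname{div}(A_j(x,u)\nabla u)=0$ have the same boundary fluxes for all boundary values near each constant. Then a single diffeomorphism $\Phi$, equal to the identity on $\partial M$, satisfies $A_2(\cdot,t)=\Phi_*A_1(\cdot,t)$ for all $t$. Here $\Phi_*$ is the usual push-forward of conductivities.

**Corollary D (minimal hypersurfaces).** Let $G_1,G_2$ be metrics on $M\times(-1,1)$. Suppose $M\times\{0\}$ is minimal for both, with Jacobi operators having trivial Dirichlet kernel. Suppose that for every small boundary value the two minimal graphs have equal area. Then the metrics are isometric near $M\times\{0\}$, by a map fixing the lateral boundary. If the hypotheses hold for every slice, the metrics are globally isometric.

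**Corollary E (semilinear equations).** Fix any metric $g$ on $M$. Consider $\Delta_gu=a_j(x,u)$, with $a_j(x,0)=0$ and admissible linearizations at $0$. If the local Dirichlet-to-Neumann maps on $\Gamma$ agree for small data, then $a_1=a_2$ near $M^\Gamma\times\{0\}$. In particular, these data determine a linear potential.

### Previous results

The strongest smooth anisotropic linear results are two 2026 preprints of OpenAI. They recover a metric [O1], or a metric and a unitary connection [O2], from one patch. Their operators are self-adjoint and have no potential. A metric and a potential were recovered together in the real-analytic case by Cârstea, Liimatainen, Lin and Trad [CLLTr]. Smooth potentials were known to be determined on special backgrounds, such as certain transversally anisotropic [DKLS] and near-Euclidean [UW] ones. Theorem B allows arbitrary smooth drifts and potentials. Both occur when a general nonlinear equation is linearized.

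Earlier nonlinear results concern particular classes of equations.

- Sun and Uhlmann [SU] proved Corollary C in dimension two, and for real-analytic coefficients in higher dimensions. For isotropic conductivities depending also on $\nabla u$, see [CFKKU].
- For areas of two-dimensional minimal surfaces, see [ABN, CLLTz]. For conformal perturbations of analytic metrics, see [BLST].
- Semilinear terms were recovered on conformally transversally anisotropic manifolds in [FO, LLLS, FLL].

To our knowledge, Theorems A and B and the corollaries are new in the stated generality.

### Method and credit

Higher order linearization goes back to [KLU]. We take a general cue from Feizmohammadi, Liimatainen and Lin [FLL]: when the linearization in which an unknown first appears does not determine it, one should *over-differentiate*. In [FLL] the resulting nonlocal interaction terms are traded for local expressions in the linear waves. Those expressions are asymptotic formulas for Gaussian beams; our formula (2) resembles them in being local.

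Here the first linearizations contain all the unknowns. However, they determine them only up to a gauge that could depend nonlocally on $f$. One more derivative gives an exact local formula, (2) below, for the difference of the two interaction terms. Its symmetry forces the gauge to be local, as in Cartan's lemma. A second linearization was also used to restrict a gauge in [SU].

The proof of Theorem B follows the scheme of [O1]. That scheme uses an exterior cap, continuation of a mixed Green kernel, its flux through shrinking spheres, a spherical harmonic estimate, and a bootstrap based on affine functions. The theorems of [O1, O2] do not cover our operators, so we give a full proof and assume none of their results. Matching points by values of solutions, and using quotients of solutions as coordinates, follow [LLS, CLLTr].

We use standard elliptic theory, unique continuation and pseudodifferential calculus. This includes the fact that a smooth family of admissible operators has a smooth family of classical first order Dirichlet-to-Neumann operators.

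## 2. Jets of solutions

Let $P$ be admissible and let $\Sigma\subset\partial M$ be nonempty and open. Let $\mathcal V_\Sigma$ be the space of solutions with boundary values in $C_c^\infty(\Sigma)$. Fix a boundary defining function $m$. For $x\in M\setminus\overline\Sigma$, define the functional $e(x):v\mapsto(v/m)(x)$ on $\mathcal V_\Sigma$.

**Lemma 1.**

(a) At each $x\in M^\circ\cup\Sigma$, the 2-jets of elements of $\mathcal V_\Sigma$ fill the hyperplane $Pv(x)=0$. In particular, their 1-jets are arbitrary.

(b) If $x\ne x'$, then $e(x)$ and $e(x')$ are linearly independent. At $x\in\partial M\setminus\overline\Sigma$, the functional $e(x)$ and its first tangential derivatives are linearly independent.

*Proof.* First let $x\in\Sigma$. A 2-jet satisfying the equation is equivalent to the tangential 2-jet of $f=v|_{\partial M}$ together with the tangential 1-jet of $\partial_\nu v$. The map $f\mapsto\partial_\nu v$ has principal symbol $|\xi|$. No nonzero polynomial multiple of $|\xi|$ is a polynomial, so these data satisfy no linear relation.

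In the other cases, let $\lambda$ be a combination of the functionals in question that annihilates $\mathcal V_\Sigma$. Put $w(y)=\lambda(G(\cdot,y))$, where $G$ is the Green kernel. Then $w$ solves a transposed Dirichlet problem. Its source is the interior part of $\lambda$, and its boundary value is a nonvanishing multiple of the boundary part.

By Green's formula, $w$ has zero Cauchy data on $\Sigma$. It therefore vanishes off the finitely many points involved, and the boundary part of $\lambda$ is zero. If $w$ is nonzero of order $k$ at an interior point, then $P^tw$ has order exactly $k+2$ there. Hence $\lambda=0$ in (b), and $\lambda$ is a multiple of $v\mapsto Pv(x)$ in (a). ∎

Suppose solutions $v^0,\dots,v^n$ have independent 1-jets at $p$, and $v^0(p)\ne0$. Then $x^i=v^i/v^0$ are coordinates near $p$, and the operator $w\mapsto P(v^0w)$ annihilates $1,x^1,\dots,x^n$. After multiplication by a nonvanishing function, this operator equals
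$$a^{ik}\partial_i\partial_k,\qquad a>0,\quad\operatorname{tr}a=n.$$
We call this a *normal chart*.

## 3. Over-differentiation: Theorem B implies Theorem A

For $k,l\in C_c^\infty(\Gamma)$, define the linear waves and their interactions by
$$v_j^k=du_j(f)[k],\qquad w_j^{kl}=d^2u_j(f)[k,l].$$
For each small $f$, Theorem B applies to the linearizations at $u_1(f)$ and $u_2(f)$. It gives $\Phi_f$ and $c_f$ with $v_2^l(\Phi_fx)=c_f(x)v_1^l(x)$.

**Smooth dependence.** Restrict $f$ to a finite-dimensional space. Suppose $(x_i,f_i)\to(x,f)$ with $x\in M^\Gamma$, and $\Phi_{f_i}x_i\to y\in M$. Choose $\Sigma\subset\Gamma$ whose closure avoids $x$, $y$ and $\Phi_fx$. Linear dependence passes to limits, so $e_2(y)$ and $e_2(\Phi_fx)$ are both proportional to $e_1(x)$. Lemma 1(b) gives $y=\Phi_fx$. Thus $\Phi_fx$ is continuous in $(x,f)$.

Locally we can now write $\Phi_f=\rho_{2,f}^{-1}\circ\rho_{1,f}$, where the $\rho_{j,f}$ are normal charts formed from the same $n+1$ boundary values. Hence $\Phi_f$ and $c_f$ are smooth in $(x,f)$.

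**The local formula.** Differentiating in the direction $k$ gives
$$w_2^{kl}(\Phi_fx)-c_f\,w_1^{kl}(x)=\dot c^{\,k}\,v_1^l(x)-dv_2^l\big(\dot\Phi^k(x)\big).\tag{2}$$
The left side is symmetric in $k$ and $l$.

Suppose $j^1v_1^k(x)=0$. Then $j^1v_2^k(\Phi_fx)=0$ by (1), so the right side of (2) vanishes after $k$ and $l$ are exchanged. By symmetry,
$$\dot c^{\,k}c_f^{-1}v_2^l(\Phi_fx)-dv_2^l\big(\dot\Phi^k(x)\big)=0\qquad\text{for all }l.$$
Lemma 1(a) gives $\dot\Phi^k(x)=0$. Put
$$J_1(x,f)=j^1u_1(f)(x),\qquad J_2(x,f)=j^1u_2(f)(\Phi_fx).$$
We have proved
$$\ker d_fJ_1\subset\ker d_fJ_2.\tag{3}$$

**Construction of $\Psi$.** Fix $x_0\in M^\Gamma$. By Lemma 1(a), there is an $(n+1)$-dimensional space $\mathcal H\subset C_c^\infty(\Gamma)$ such that $J_1$, restricted to $M^\Gamma\times\mathcal H$, is a local diffeomorphism at $(x_0,0)$. Define $\Psi=J_2\circ J_1^{-1}$ using this restriction.

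Let $f$ be any small boundary value, and let $x$ be near $x_0$. The implicit function theorem gives a path $f_\lambda\in\lambda f+\mathcal H$, $0\le\lambda\le1$, with $f_1=f$, along which $J_1(x,\cdot)$ is constant. By (3), $J_2(x,\cdot)$ is also constant along it. Hence $J_2=\Psi\circ J_1$ for all small $f$.

The local definitions therefore agree near the background graph and patch on a neighborhood of it. Exchanging the two equations gives the inverse. This proves assertion 3. Assertion 2 follows because $\Phi_f$ fixes $\Gamma$ and the measurements agree.

The pullbacks of $du-p\,dx$ by $J_1$ and $J_2$ vanish in the $x$ directions. In the direction $k$ they equal $v_1^k(x)$ and $c_fv_1^k(x)$. Thus $\Psi$ is a contact transformation. By Lemma 1(a), the 2-jets of the solutions $u_j(f)$ fill a neighborhood of the background in $\{F_j=0\}$. This proves assertion 1.

**Quasilinear equations.** Work at a jet $J_1(x,f)$, and subtract $u_j(f)$ from the respective unknowns. On the contact plane, $d\Psi$ is conformally symplectic and preserves $\{\dot p=0\}$. In suitable linear coordinates it has the form
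$$(\dot x,\dot p)\mapsto(\dot x+C\dot p,\ c\,\dot p),\qquad C=C^T,$$
and the principal matrix of $F_1$ is $I$.

A Hessian $S$ is then sent to $cS(I+CS)^{-1}$. If $a_2$ is the principal matrix of $F_2$, assertion 1 gives
$$\operatorname{tr}\big(a_2S(I+CS)^{-1}\big)=0\quad\text{for all small trace-free symmetric }S.$$
The linear term shows that $a_2$ is a multiple of $I$. The quadratic term gives $\operatorname{tr}(SCS)=0$. Taking off-diagonal $S$ in an eigenbasis of $C$ gives $C_{ii}+C_{kk}=0$ for $i\ne k$. Since $n\ge3$, we get $C=0$.

So the new base point is independent of $p$. By the contact condition, so is the new value of $u$. This proves assertion 4. ∎

## 4. Proofs of the corollaries

**Corollary C.** Let $\Phi_t$ be the diffeomorphism obtained by linearizing at the constant solution $t$. Constants solve both linearized equations, so $c=1$. By Section 3, $\Phi_t$ is smooth in $t$.

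Fix $t$ and change coordinates so that $\Phi_t=\mathrm{id}$. The two linearized operators are then proportional. Their divergence form makes the factor constant, and equality of the fluxes makes it one. Thus $A_1(\cdot,t)=A_2(\cdot,t)=:A$. It remains to show that $Y=\partial_t\Phi_t$ vanishes.

Assertions 3 and 4, applied to constants $t'$ near $t$, give $\psi(x,t')=(\Phi_{t'}x,t')$. Hence $u_2(\Phi_{u_1(x)}x)=u_1(x)$ for corresponding solutions. Expanding $u_j=t+\tau v+\tau^2w_j+O(\tau^3)$ gives $w_1-w_2=v\,Yv$. Therefore
$$\operatorname{div}\big(A\nabla(v\,Yv)\big)=\operatorname{div}\big(v\,\partial_t(A_2-A_1)\nabla v\big).$$
At a point where $v=0$, the only term containing second derivatives is $2D^2v(A\nabla v,Y)$. By Lemma 1(a), the symmetric product of $A\nabla v$ and $Y$ must be a multiple of $A$. It has rank at most $2<n$, so it is zero. Since $\nabla v$ is arbitrary, $Y=0$. ∎

**Corollary D.** The area integrand $L_j(x,u,p)$ has positive definite Hessian in $p$. The first variation of area determines $\mathcal B_j=\nu\cdot\partial_pL_j$. Theorem A gives a diffeomorphism $\psi$ fixing the lateral boundary, such that $G_1$ and $\psi^*G_2$ have the same minimal surface equation for small slopes.

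Comparing principal symbols shows that these metrics are proportional on an open set of hyperplanes at each point. Hence $\psi^*G_2=e^{2\omega}G_1$. The mean curvatures satisfy $H_2=e^{-\omega}(H_1+n\,\partial_N\omega)$. Thus $\partial_N\omega=0$ for an open set of normals $N$, and $\omega$ is constant. Equality of areas gives $\omega=0$.

If all slices satisfy the hypotheses, each local isometry equals $(x,t)\mapsto(\Phi_tx,t)$. They patch because $\Phi_t$ is unique. ∎

**Corollary E.** By Theorem B, $\Phi_f^*g=e^{2\omega}g$. On $\Gamma$ we have $\omega=0$ and $d\Phi_f=I$. Comparing the mean curvatures of $\Gamma$ gives $\partial_\nu\omega=0$. So $\Phi_f$ has the 2-jet of the identity on $\Gamma$. In dimension at least three, a conformal map is determined by its 2-jet at one point. Hence $\Phi_f=\mathrm{id}$.

Neither linearization has a drift, so $dc_f=0$ and $c_f=1$. Integrating in $f$ gives $u_1(f)=u_2(f)$. By Lemma 1(a), the graphs of these solutions fill a neighborhood of $M^\Gamma\times\{0\}$. ∎

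## 5. Reduction of Theorem B to a local statement

A *fundamental kernel* for $P$ is a distribution $G$ with $P_xG=P_y^tG=\delta(x-y)$.

**Proposition 2.** Let $B\Subset U\subset\mathbb R^n$ be open balls. Let $P=a^{ik}\partial_i\partial_k$ and $Q=b^{ik}\partial_i\partial_k$ on $U$, where $a,b>0$ have trace $n$ and agree on $B$. Assume:

- $P$ and $Q$ have fundamental kernels $G_P,G_Q$ that agree on $B\times B$.
- There are finitely many pairs with $Qv^\mu=P\tilde v^\mu=0$ on $U$ and $v^\mu=\tilde v^\mu$ on $B$.
- The Hessians of the $v^\mu$ span $\{S:b^{ik}S_{ik}=0\}$ at each point of $\overline B$.

Then $a=b$ near $\overline B$.

We prove this in Section 6. Here we deduce Theorem B.

**Boundary jets.** Fix $x_0\in\Gamma$. At a point of $\Gamma$, the 1-jet of $v_j^f$ is equivalent to $(f,df,\mathcal B_jv_j^f)$. So the same $n+1$ boundary values give normal charts for both operators at $x_0$, and we may take $v_j^0(x_0)>0$.

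The charts agree on $\Gamma$, and equality of the measurements gives $Z_1x^i=Z_2x^i$. Thus they map $M$ to the same side of the same hypersurface. The functions $w_j=v_j^f/v_j^0$ have equal Cauchy data there.

We claim that $h=a_2-a_1$ vanishes to infinite order on this hypersurface. Use boundary normal coordinates $(x',t)$ for $a_2$, and suppose $h=t^mh_m$ with $m\ge0$. Take $w_j=\chi e^{i\tau x'\cdot\xi}$ on the boundary, with $\chi$ a cutoff.

The leading term of the usual boundary layer expansion of $w_1$ is $\chi e^{\tau(ix'\cdot\xi-\lambda t)}$. Here $\operatorname{Re}\lambda>0$, and $\zeta=i\xi-\lambda\,dt$ is null for $a_1$. The leading term of $w_2-w_1$ is $\tau^{-m}\chi e^{i\tau x'\cdot\xi}Z(\tau t)$, where $Z$ decays and
$$Z''-|\xi|^2Z=-h_m(\zeta,\zeta)\,y^me^{-\lambda y},\qquad Z(0)=Z'(0)=0.$$
Integrating against $e^{-|\xi|y}$ gives $h_m(\zeta,\zeta)=0$. In an $a_1$-orthonormal frame these covectors are $(i\xi,-|\xi|)$. Taking real and imaginary parts shows that $h_m$ is a multiple of $a_1$ on the boundary. It is trace-free, so it vanishes there. Induction proves the claim.

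**A common cap.** Multiply the unknowns and the operators by global positive functions so that the operators have their normal form near $x_0$. Extend $a_1$ across the boundary, and use the same extension for $a_2$. Push the boundary outward by a small smooth bump around $x_0$.

This gives manifolds $M_1,M_2$ with a common connected open cap $E_0$. The operators remain admissible if the bump is small. Let $\Sigma$ be a relatively compact open piece of the outer boundary of the cap.

Solutions with the same source in $C_c^\infty(E_0)$ and the same boundary value in $C_c^\infty(\Sigma)$ agree on $E_0$. Indeed, replace the first solution, inside $M$, by the $P_2$-solution with the same trace. The Cauchy data match, so the result is the second solution. In particular, the Green kernels agree on $E_0\times E_0$.

**Matching points.** Regard $e_1(x)$ and $e_2(y)$ as functionals on $C_c^\infty(\Sigma)$. Write $y=\Phi(x)$ when they are proportional, and put $\Phi=\mathrm{id}$ on $\overline\Sigma$. By Lemma 1(b), this is an injective partially defined map. It is the identity on $E_0$ and near $\overline\Sigma$, and its graph is closed. It is therefore a homeomorphism between compact sets.

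Let $E$ be the component containing $E_0$ of the interior of $\{x\in M_1^\circ:\Phi(x)\in M_2^\circ\}$.

If $p$ and $\Phi(p)$ are interior points, a generic choice of $n+1$ boundary values gives normal charts at both. In these charts, $\Phi$ is the identity wherever it is defined, and corresponding normalized solutions agree there. By Lemma 1(a), $a_1=a_2$ on the part of the chart lying in $E$.

Thus on $E$ the map $\Phi$ is a smooth conformal embedding. It relates the solutions and the operators as in Theorem B, with nonvanishing $c$ and $c'$. Transport the second Green kernel to $E\times E$ by this equivalence. Its difference from the first is annihilated by the elliptic operator $P_{1,x}+P_{1,y}^t$ and vanishes on $E_0\times E_0$. So the kernels agree on $E\times E$.

**No interior frontier.** Suppose $p\in\partial E\cap M_1^\circ$, and put $q=\Phi(p)$.

Assume first that $q\in\partial M_2$. By Lemma 1, we can choose a normal chart at $p$ whose corresponding quotients $\rho=(v_2^i/v_2^0)_i$ are smooth near $q$, with $d\rho(q)\ne0$. Evaluating $P_2(v_2^0\rho^i)-\rho^iP_2v_2^0=0$ at $q$ gives $\partial_\nu\rho(q)=0$. But $\rho$ represents $\Phi^{-1}$ on $\Phi(E)$ near $q$. So $d\rho(q)$ is a limit of conformal linear maps, and is either zero or invertible. This is a contradiction.

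Hence $q$ is interior. Use common normal charts with range $U$. Choose a ball $B\subset E$, with $\overline B\subset U$, whose boundary meets $\partial E$. By Lemma 1(a) and the equality of kernels, Proposition 2 applies. The operators therefore agree on a larger ball. By unique continuation, so do all corresponding normalized solutions. The larger ball then lies in $E$, a contradiction.

**Conclusion.** We have $E=M_1^\circ$, and $\Phi(E)=M_2^\circ$ by symmetry. On the cap, $\Phi=\mathrm{id}$ and $c=c'=1$. So $c,c'>0$, and $\Phi$ restricts to a diffeomorphism of $M^\circ$ that is smooth up to the boundary near $x_0$.

Undo the initial multiplications. Unique continuation from the Cauchy data near $x_0$ gives (1) for every $f\in C_c^\infty(\Gamma)$. By Lemma 1(b), relation (1) determines $(\Phi,c)$. So this pair does not depend on $x_0$, and it extends as required to all of $\Gamma$. ∎

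## 6. Proof of Proposition 2

Put $h=a-b$, $z^\mu=\tilde v^\mu-v^\mu$ and $z=(z^\mu)$. These vanish on $B$, and hence to infinite order on $\partial B$. We have $Pz^\mu=-h^{ik}\partial_i\partial_kv^\mu$. Since $h$ is trace-free, the spanning hypothesis gives smooth matrices $e_\mu$ with
$$h=\sum_\mu e_\mu\,Pz^\mu\quad\text{near }\overline B.\tag{4}$$

Call $H(x,y)$ a *bisolution* if $P_xH=Q_y^tH=0$. Bisolutions are smooth and obey unique continuation, because $P_x+Q_y^t$ is elliptic. Off the diagonal, define a bisolution by
$$H=G_Q\ \text{ on }B\times U,\qquad H=G_P\ \text{ on }U\times B.$$
All extensions of $H$ below are extensions as bisolutions.

Let $g=b^{-1}$. Let $d_B$ be the signed Euclidean distance to $\partial B$, negative in $B$, and put $t=d_B-\lambda_0d_B^2$. For large $\lambda_0$, on a collar $|t|\le t_0$ we have
$$\operatorname{tr}_\Pi\nabla^2t\le-1+C|\Pi^\perp\nabla t|^2\tag{5}$$
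for every 2-plane $\Pi$. Norms, projections and derivatives in (5) refer to $g$.

### 6.1. An extension lemma

A *weight* for $P$ on $\overline X$ is a smooth function $\theta$ with $d\theta\ne0$ whose Hessian, in the metric of $P$, has positive trace on every 2-plane containing $\nabla\theta$. This is Hörmander's bracket condition, and it is conformally invariant. His Carleman estimate [H, Theorem 8.3.1] implies
$$\|e^{k\theta}u\|_{L^2}\le\|e^{k\theta}Pu\|_{L^2}\qquad(u\in C_c^\infty(X),\ k\text{ large}).\tag{6}$$
If $d\psi\ne0$ on $\overline X$, then $e^{A\psi}$ is a weight for large $A$.

**Lemma 3.** Let $X,Y$ be bounded open sets, with weights $\theta$ for $P$ on $\overline X$ and $\varphi$ for $Q$ on $\overline Y$. Let $H$ be a bisolution on an open set $\Omega$ containing both
$$\{\theta+\varphi\ge0\}\cap\partial(X\times Y)\quad\text{and}\quad\{\theta>0,\ \varphi\ge0\}\cap(\overline X\times\overline Y).$$
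For sufficiently large open sets $X'\Subset X$ and $Y'\Subset Y$ and small $c>0$, there is a bisolution on
$$(X'\cap\{\theta>-c\})\times(Y'\cap\{\varphi>-c\})$$
that equals $H$ where $\theta>0$ and $\varphi>0$. The choices depend only on $X,Y,\theta,\varphi,\Omega$.

*Proof.* By compactness, choose $X',Y',c$ so that $\Omega$ contains every point of $(\overline X\times\overline Y)\setminus(X'\times Y')$ with $\theta+\varphi\ge-4c$. Outside $X'\times Y'$, put $\tilde H=\beta(\theta+\varphi)H$, where $\beta=0$ near $(-\infty,-4c]$ and $\beta=1$ on $[-3c,\infty)$. Then $P_x\tilde H$ and $Q_y^t\tilde H$ are supported in $\{\theta+\varphi\le-3c\}$.

Duality and (6) for $Q^t$ give linear right inverses $R_k$ of $Q$ on $Y$ with $\|e^{-k\varphi}R_k\psi\|\le\|e^{-k\varphi}\psi\|$. Fix $\chi\in C_c^\infty(Y)$ equal to one near $\overline{Y'}$. For $\psi\in C_c^\infty(Y'\cap\{\varphi>-c\})$, put
$$u_k=\chi R_k\psi,\qquad\psi_k=\psi-Qu_k.$$
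Then $\psi_k$ is supported outside $\overline{Y'}$, and the interior energy estimate gives
$$\|e^{-k\varphi}u_k\|+\|e^{-k\varphi}\psi_k\|\le Ck\|e^{-k\varphi}\psi\|\le Cke^{ck}\|\psi\|.\tag{7}$$

Define $F_k(x)=\int\tilde H(x,y)\psi_k(y)\,dy$. On $X$ we have $|e^{k\theta}PF_k|\le Cke^{-2ck}\|\psi\|$. For $x\notin X'$, integration by parts gives
$$F_{k+1}-F_k=\int(Q_y^t\tilde H)(u_k-u_{k+1})\,dy.$$
So outside $X'$ this difference and its first derivatives satisfy the same weighted bound. Apply (6) to the difference times a cutoff equal to one on $X'$. We obtain
$$\|F_{k+1}-F_k\|_{L^2(X'\cap\{\theta>-c\})}\le Cke^{-ck}\|\psi\|.$$

Thus $\psi\mapsto\lim F_k$ is a bounded operator. Its kernel $\hat H$ satisfies $P_x\hat H=0$. If $\psi=Qu$ for a test function $u$ on $Y'\cap\{\varphi>-c\}$, then $\psi_k=Q(u-u_k)$. The same argument, applied to $F_k$ itself, gives $F_k\to0$. Hence $Q_y^t\hat H=0$.

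Finally, let $\theta(x)>0$ and $\operatorname{supp}\psi\subset\{\varphi>0\}$. For some $0<c'<c$, the function $H(x,\cdot)$ is defined on $\{\varphi\ge-2c'\}$. Cut it off to a function $H'$ that equals it on $\{\varphi\ge-c'\}$. By (7), $u_k$ and $\psi_k$ tend to zero on $\{\varphi\le-c'\}$. Therefore
$$F_k(x)=\int H'(\psi-Qu_k)\,dy+o(1)=\int H(x,y)\psi(y)\,dy+o(1).\qquad∎$$

### 6.2. The first extension

**Lemma 4.** For some $\eta,\rho>0$, the kernel $H$ extends to
$$W=\{|t(x)|<\rho,\ \ 0<|x-y|<\rho,\ \ \min(t(x),t(y))<\eta|x-y|\}.$$

*Proof.* Fix $\xi\in\partial B$. Translate $\xi$ to $0$, rotate, and dilate a small length $\lambda$ to one. Then $B$ contains fixed balls $B_2\subset B_3$, of radii 2 and 3, tangent to $\partial B$ at $0$. Let $o$ be the center of $B_2$. The rescaled operators are uniformly elliptic and bounded in $C^\infty$.

Take $X=\{|x|<1/4\}$ and $Y=\{1/2<|y|<3,\ |y-o|>1/4\}$. On the annulus $1/2\le|y|\le3$ there is a smooth function $\psi$, positive inside and zero on the boundary, with critical points only in $|y-o|<1/4$ [FI, Lemma 1.1]. Put
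$$\varphi=e^{A\psi}-2,\qquad\theta=A'\big(e^{-A|x-o|^2}-e^{-4A}\big).$$
For large $A$ these are weights, uniformly in $\xi$ and $\lambda$, and $\varphi>0$ on $3/4\le|y|\le3/2$. The function $\theta$ is positive exactly on $B_2$. Choose $A'$ so that $\theta<-\max\varphi$ on $\partial X\setminus B_3$.

Lemma 3 applies on the set where $x\in B_3$ or $y\in B_3$, with $x\ne y$. In the original coordinates it extends $H$, from $x\in B$, to
$$\{|x-\xi|<\eta'\lambda\}\times\{3\lambda/4<|y-\xi|<3\lambda/2\},$$
where $\eta'$ is independent of $\xi$ and $\lambda$.

Suppose $0\le t(x)<\eta|x-y|$ with $\eta$ small. Take $\xi$ nearest to $x$ and $\lambda=|y-\xi|$. The extension is the unique continuation of $H(\cdot,y)$ along the radial segment to $x$, so it is single-valued. The region $t(y)<\eta|x-y|$ is treated symmetrically.

A point in both regions is joined within their intersection to $B\times B$, by moving $x$ and $y$ radially inward at equal speed. Hence the extensions agree. ∎

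### 6.3. Negatively curved conformal metrics

Fix $\sigma>0$, and take $t_1\ll\min(t_0,\eta\rho)$ sufficiently small depending on $\sigma$. For $0\le s\le t_1$ and $0<\delta\le t_1$, define $\varrho>0$ by
$$\varrho+\delta\log(\varrho/\delta)=t-s.$$
Set
$$r=\sigma\varrho,\quad\ell=\varrho+\delta,\quad\epsilon=r/\ell,\quad\kappa=\epsilon^2\ell+\epsilon^3/\sigma,\quad\tilde g=r^{-2}g.$$
Then $\partial_t\log r=1/\ell$ and $\partial_t\ell=\epsilon/\sigma\le1$. Also,
$$\tfrac12(t-s)\le\varrho\le\max(\delta,t-s),\qquad\kappa\ge r^2/\ell,\qquad\epsilon^3\le\sigma\kappa.\tag{8}$$

The conformal change formula and (5) give
$$\mathrm{Sec}_{\tilde g}(\Pi)=\epsilon^2\Big[\ell^2\mathrm{Sec}_g(\Pi)+\ell\operatorname{tr}_\Pi\nabla^2t-\frac\epsilon\sigma|\Pi\nabla t|^2-|\Pi^\perp\nabla t|^2\Big]\le-c_0\kappa.\tag{9}$$
Here we have decreased $t_0$ once, and $c_0>0$ is independent of all the parameters.

Along a curve of $\tilde g$-length at most $L$, both $r$ and $\ell$ change by a factor at most $e^{C\sigma L}$. For small $t_1$, such curves starting at a point $x$ with $|t(x)|\le t_1$ remain in the collar. By (9), $\exp_x$ is then a local diffeomorphism on the ball of radius $L$.

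A loop at $x$ of length at most 4 contracts, linearly in polar coordinates about the center of $B$, through loops of length less than some $L(\sigma)$. Lifting this homotopy by $\exp_x$ shows that $\exp_x$ is injective on the ball of radius 2.

Let $K_s(x)$ be the closed unit $\tilde g$-ball about $x$. It is a smooth ball. It lies between Euclidean balls with radii comparable to $r(x)$, with constants depending on $\sigma$. It shrinks strictly as $s$ increases. Put
$$\Omega_s=\{(x,y):|t(x)|<t_1,\ |x-y|<\rho,\ y\notin K_s(x)\}.$$

We say that $H$ *reaches* $s$ if it extends to $\Omega_s$ from the part where $x\in B$. This property passes to increasing limits of $s$. All extensions below agree for $\rho/2<|x-y|<\rho$, by continuation from $x\in B$. Unique continuation in $y$ then makes them consistent on connected fibers.

### 6.4. Shrinking the balls

**Lemma 5.** Suppose $H$ reaches $s<t_1$, and $|h|+|\partial h|\le r^2$ for $|t|\le t_1$. Suppose that over $t(x)>t_1/2$ it extends to $\Omega_{s'}$ for some $s'>s$. Then $H$ reaches some $s''>s$.

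*Proof.* Let $d$ be the $\tilde g$-distance, and suppose $d(x_0,y_0)=1$. Use normal coordinates $X$ at $x_0$ and $Y$ at $y_0$. Split them into components parallel and perpendicular to the joining geodesic. The second variation formula gives
$$d-1=Y^\parallel-X^\parallel+\tfrac12\int_0^1\big(|J'|^2-\mathrm{Sec}\,|J|^2\big)+o(|X|^2+|Y|^2),$$
where $J$ is the normal Jacobi field with endpoints $X^\perp$ and $Y^\perp$.

By (9), the integral is at least $8\mu(|X^\perp|^2+|Y^\perp|^2)$, with $\mu=c(\sigma)\kappa(x_0)$. Put
$$\theta=-X^\parallel+\mu\big(2|X^\perp|^2-|X^\parallel|^2\big),\qquad\varphi=Y^\parallel+\mu\big(2|Y^\perp|^2-|Y^\parallel|^2\big).$$
Near $(x_0,y_0)$ we then have
$$\theta+\varphi\le d-1-\tfrac\mu2(|X|^2+|Y|^2).$$

At the centers, both Hessians have trace $2\mu$ on planes containing the gradient. Thus $\varphi$ is a weight for $Q$ near $y_0$. Replacing $\tilde g$ by $r^{-2}a^{-1}$ changes the trace for $\theta$ by $O(\mu r^2+\epsilon r^2)$. Since $\epsilon r^2\le\sigma\ell\kappa$, this is less than $\mu$ for small $t_1$. So $\theta$ is a weight for $P$ near $x_0$.

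Lemma 3, applied on small balls, gives a bisolution near $(x_0,y_0)$. By unique continuation it equals $H$ on the side $d>1$. These local extensions patch in a tubular neighborhood of the hypersurface $d=1$.

The required extension is already given over $t(x)<0$ and over $t(x)>t_1/2$. Compactness of the remaining part gives $s''$. ∎

**Lemma 6.** For every $\gamma>0$ there is $t_\gamma>0$ such that $H$ extends to
$$\{|t(x)|<t_\gamma,\ \ \gamma\max(t(x),0)<|x-y|<\rho\}.$$

*Proof.* In this proof $\sigma$ is large. Consider nearby distinct points with $m=\min(t(x),t(y))\ge\eta|x-y|$. Then $t(x)\le C_1m$, and a curve of Euclidean length at most $C|x-y|$ joins the points within $\{t\ge m\}$. If $s\le m/2$, then (8) gives $d(x,y)\le C/(\sigma\eta)$. Fix $\sigma$ so that this is less than one.

It follows that $\Omega_0\subset W$. With $s_1=t_1/(8C_1)$, the part of $\Omega_{2s_1}$ over $t(x)>t_1/2$ also lies in $W$.

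Take $\delta=\delta_0t_1$. For $0\le t,s\le t_1$ we have $r\ge c(\delta_0)t_1$. Since $h$ is flat at $t=0$, the bound in Lemma 5 holds once $t_1$ is small. Lemma 5 and passage to increasing limits show that $H$ reaches $s_1$.

For $t(x)\le s_1$, (8) places $K_{s_1}(x)$ within distance $C\delta_0s_1$ of $x$. Choose $\delta_0$ with $C\delta_0\le\gamma/2$. Then $H$ extends to $\{|t(x)|<s_1,\ \gamma s_1/2<|x-y|<\rho\}$ for every small $s_1$. The union of these sets with the original domain proves the lemma. ∎

### 6.5. An estimate on the sphere bundle

From now on $\sigma$ is small. In this subsection, assume that $H$ reaches some $s''>s$ and that
$$\sum_{k\le6}|\partial^kh|\le r^2\qquad(|t|\le t_1).\tag{10}$$
Constants in this subsection are independent of $\sigma,t_1,s,\delta$.

**The flux operator.** If $Qv=0$ near $K_s(x)$, define
$$Tv(x)=\int H(x,y)\,Q(\chi v)(y)\,dy,$$
where $\chi$ is a cutoff equal to one near $K_s(x)$. The integral does not depend on $\chi$. Since $\chi$ can be held fixed as $x$ varies slightly, $P(Tv)=0$.

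For $x\in B$ we have $Tv(x)=v(x)$. By unique continuation, $T$ fixes affine functions and $Tv^\mu=\tilde v^\mu$.

**Operators on a sphere.** Identify functions on $S^{n-1}$ with their harmonic extensions. Put
$$D=\omega\cdot\partial_\omega+\tfrac{n-2}2,\qquad A_i=\partial_{\omega_i},\qquad M_{ij}=\omega_i\partial_{\omega_j}-\omega_j\partial_{\omega_i}.$$
These are first order pseudodifferential operators on the sphere, and $D$ is positive and elliptic. Use the inner product $\langle\phi,\phi'\rangle=\int_{S^{n-1}}(D\phi)\phi'$, with norm $\|\cdot\|$.

For a homogeneous harmonic polynomial $\phi$, the polynomial $2\omega_iD\phi-|\omega|^2\partial_i\phi$ is harmonic of one higher degree. Pairing it with harmonics of that degree shows that
$$A_i^*=2\omega_iD-|\omega|^2\partial_{\omega_i}.$$
With summation over repeated indices, direct calculation gives
$$A_iA_i=0,\quad[A_j,A_i^*]=2\delta_{ij}D+2M_{ij},\quad A_i^*A_j-A_j^*A_i=2(D-1)M_{ij}.\tag{11}$$

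Use these operators on the fibers $S_x$ of the unit sphere bundle of $\tilde g$. Let $\nabla_i$ denote horizontal covariant differentiation in an orthonormal frame. The operators in (11) are parallel.

Write $\mathcal O^m(\epsilon^k)$ for families of order $m$ pseudodifferential operators on the fibers whose $j$-th horizontal derivatives have seminorms $O(\epsilon^{k+j})$. We need only finitely many $j$, and at most six derivatives fall on $h$.

**Differentiating traces.** Write
$$r^2Q=(\nabla_i+\alpha_i)(\nabla_i+\alpha_i)+q,$$
with a real one-form $\alpha$ and a function $q$. This absorbs the drift into a connection.

We have $|\partial_t^k\varrho|\le C_k\varrho\,\ell^{-k}$. Fix $x_0$, put $\epsilon_0=\epsilon(x_0)$, and use the coordinates $x'=(x-x_0)/\ell(x_0)$. On a fixed ball, the metric $\epsilon_0^2\tilde g$, its inverse, $\alpha$ and $\epsilon_0^{-2}q$ are bounded in $C^\infty$.

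Consequently $|\alpha|_{\tilde g}=O(\epsilon)$, while $q$, $d\alpha$ and the curvature tensor lie in $\mathcal O^0(\epsilon^2)$. By (10) and $r\le\epsilon$, the operator $r^2(P-Q)$ is a second order polynomial in $\nabla+\alpha$ with coefficients in $\mathcal O^0(\epsilon^2)$.

For $Qv=0$ and $|\omega|\le1$, put
$$\hat v(x,\omega)=\exp\Big(\int_x^{\exp_x\omega}\alpha\Big)\,v(\exp_x\omega),$$
where the integral is along the radial geodesic. Then
$$(\Delta_\omega+\epsilon_0^2E_2)\hat v=0,\qquad(\nabla_i+\alpha_i)\hat v=(\partial_{\omega_i}+\epsilon_0^2E_{1,i})\hat v.\tag{12}$$
Here $E_2$ and $E_{1,i}$ are differential operators in $\omega$ of orders two and one. Their coefficients are bounded in $C^\infty$ in $(x',\omega)$.

The first identity is the expansion of the equation in normal coordinates and radial gauge. For the second, compare the Jacobi fields with initial data $(e_i,0)$ and $(0,e_i)$. Their endpoint values differ by $O(\epsilon_0^2)$. The variations of $\int\alpha$ consist of endpoint terms and integrals of $d\alpha=O(\epsilon_0^2)$.

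On $|\omega|=1$, eliminate the radial derivative using the Dirichlet-to-Neumann operator of the first equation in (12). This gives
$$(\nabla_i+\alpha_i)\hat v=\big(A_i+\mathcal O^1(\epsilon^2)\big)\hat v.\tag{13}$$

**The equation for the density.** The kernel $H$ is smooth across $\partial K_s(x)$. Green's formula and the same Dirichlet-to-Neumann operator give a smooth function $\Theta$ on the sphere bundle such that
$$Tv(x)-v(x)=\langle\Theta(x),\hat v(x)\rangle.$$
The traces $\hat v(x)$ are dense, as one sees by solving Dirichlet problems on slightly larger balls. So $\Theta=0$ over $B$.

Since $T$ fixes affine functions, we may subtract the affine Taylor polynomial of $v^\mu$ at $x$. This gives
$$\langle\Theta,\hat1\rangle=0,\qquad|z|\le Cr^2\|\Theta\|.\tag{14}$$

Put $\mathcal X=A_i^*\nabla_i$. By (13) and $A_i^*A_i^*=0$, we have $r^2P\langle\Theta,\hat v\rangle=\langle L\Theta,\hat v\rangle$, where
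$$L=\nabla_i\nabla_i+2\mathcal X+R_0^{ij}\nabla_i\nabla_j+R_1^i\nabla_i+R_2,\qquad R_m\in\mathcal O^m(\epsilon^2).$$
The coefficient $R_0$ is a real symmetric tensor on the base.

On the other hand, $P(Tv-v)=-h^{ik}\partial_i\partial_kv$, and interior estimates give $r^2|\partial^2v(x)|\le C\|\hat v(x)\|$. Hence
$$\|L\Theta\|\le C|h|.\tag{15}$$

**Lemma 7.** If $\sigma$ is small enough, every compactly supported smooth $\phi$ with $\langle\phi,\hat1\rangle=0$ on each fiber satisfies
$$\int\kappa\|\phi\|^2\,dV_{\tilde g}\le C\int\|L\phi\|^2\,dV_{\tilde g}.$$

*Proof.* Let $\nabla^v$ be the gradient on the fiber. The horizontal commutator is
$$\mathcal R_{ij}=[\nabla_i,\nabla_j]=-(R(e_i,e_j)\omega)\cdot\nabla^v\in\mathcal O^1(\epsilon^2).$$
We have $\mathcal X^*=-A_i\nabla_i$. Split second derivatives into symmetric and antisymmetric parts and use (11). This gives the Pestov-type identity
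$$[\mathcal X^*,\mathcal X]=-2D\nabla_i\nabla_i+DM_{ij}\mathcal R_{ij}.$$

The rotation fields $M_{ij}$ and $\mathcal R_{ij}$ commute with $D$. Integration by parts on a fiber gives
$$\langle DM_{ij}\mathcal R_{ij}\phi,\phi\rangle=-2\int_{S_x}\mathrm{Sec}(\omega,\nabla^vD\phi)\,|\nabla^vD\phi|^2.$$
Since $\hat1=1+O(\epsilon)$, the constant mode of $\phi$ is $O(\sigma)\|\phi\|$. Put $N_1=\|D^{1/2}\nabla\phi\|$ and $N_2=\|D^{3/2}\phi\|$. By (9),
$$\int\langle[\mathcal X^*,\mathcal X]\phi,\phi\rangle\ge\int(2N_1^2+c\kappa N_2^2).\tag{16}$$

The second horizontal derivatives cancel in
$$L^*-L=2(\mathcal X^*-\mathcal X)+\mathcal O^1(\epsilon^2)\nabla+\mathcal O^2(\epsilon^2).$$
Expanding $[L^*,L]=[L^*-L,L]$ therefore gives
$$[L^*,L]=4[\mathcal X^*,\mathcal X]+\mathcal O^1(\epsilon^2)\nabla\nabla+\mathcal O^2(\epsilon^2)\nabla+\mathcal O^3(\epsilon^3).\tag{17}$$
The orders in (17) follow from three facts:

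- A commutator of scalar fiber operators of orders $m$ and $m'$ has order $m+m'-1$.
- The coefficients of $\nabla\nabla$ in $L$ commute with fiber operators. So third horizontal derivatives cancel, up to curvature terms.
- Every remainder term with no horizontal derivative of $\phi$ contains either a derivative of an $\epsilon^2$ coefficient or a product of two such coefficients.

After one horizontal integration by parts, the remainder in (17) contributes at most
$$C\int\big(\epsilon^2N_1^2+\epsilon^2N_1N_2+\epsilon^3N_2^2\big)\le C\sigma\int(N_1^2+\kappa N_2^2).$$
Here we used $\epsilon\le\sigma$ and (8). For small $\sigma$, this is absorbed by (16). Finally, $\int\|L\phi\|^2\ge\int\langle[L^*,L]\phi,\phi\rangle$. ∎

### 6.6. Closing the argument

Fix $\sigma\le1$ as in Lemma 7. By (8), $K_s(x)$ contains the Euclidean ball of radius $c\sigma(t(x)-s)$ when $t(x)>s$. Apply Lemma 6 with $\gamma\ll c\sigma$, and fix a small $t_1<t_\gamma$.

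Then $H$ reaches $0$ for every $\delta$. For $s\le t_1/4$ and $t(x)\ge t_1/2$, the spheres $\partial K_s(x)$ lie in a fixed compact subset of the domain in Lemma 6. Since $h$ is flat, we may also take $t_1$ so small that
$$\sum_{k\le6}|\partial^kh|\le\tfrac12\big(\sigma\max(t,0)/3\big)^2\qquad(|t|\le t_1).\tag{18}$$
Constants below may depend on $\sigma$ and $t_1$, but not on $s$ or $\delta$.

**Improving (10).** Suppose $s<t_1/4$, that $H$ reaches $s$, and that (10) holds. By Lemma 5, Section 6.5 applies.

Let $\chi(t)$ equal one for $t\le t_1/2$ and zero for $t\ge3t_1/4$. On the support of $d\chi$, the function $r$ is bounded below and bounded in $C^\infty$, and $H$ is a fixed smooth function near the spheres. So $[L,\chi]\Theta$ is uniformly bounded.

Apply Lemma 7 to $\chi\Theta$, and use (14), (15) and $\kappa\ge r^2$. We get
$$I:=\int_{|t|\le t_1}r^{-n-2}|z|^2\,dx\le C+C\int_{|t|\le t_1}r^{-n}|h|^2\,dx.\tag{19}$$

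Let $0\le t(x)\le t_1$. Choose a Euclidean ball of radius $\lambda=c\,r(x)^\vartheta$, contained in $\{-t_1\le t\le t(x)\}$, with $x$ on its boundary. On this ball $r\le r(x)$. Taylor's theorem and equivalence of norms on polynomials give
$$|\partial^kz(x)|\le C\lambda^{-k-n/2}\,r(x)^{n/2+1}I^{1/2}+C_N\lambda^{N-k}.$$
Take $\vartheta(8+n/2)=1/4$, and then take $N$ large. Using this bound for $k\le8$, together with (4), we obtain
$$\sum_{k\le6}|\partial^kh|\le Cr^{n/2+3/4}(1+I^{1/2}).\tag{20}$$

The last integrand in (19) is therefore at most $Cr^{3/2}(1+I)$. Where $r$ is below a small fixed threshold, its contribution is absorbed into the left side. Elsewhere $r^{-n}|h|^2$ is bounded. Thus $I\le C$. Since $n\ge3$, (20) becomes
$$\sum_{k\le6}|\partial^kh|\le C_2\,r^{9/4}.\tag{21}$$

Choose $r_*>0$ with $C_2r_*^{1/4}\le1/2$, and put $s_*=\min(r_*,t_1/5)$. These numbers do not depend on $\delta$. Suppose $s\le s_*$.

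- Where $r\le r_*$, estimate (21) improves the right side of (10) to $r^2/2$.
- Where $r\ge r_*$, we have $t\le s+2r/\sigma\le3r/\sigma$, so (18) gives the same improvement.

**Continuity in $s$.** Fix $\delta$. Consider the set of $s\in[0,s_*]$ such that $H$ reaches $s$ and (10) holds. It contains $0$ by (8) and (18), and it is a closed interval. By Lemma 5 and the strict improvement, it is also relatively open. Hence it contains $s_*$.

At $s=s_*$, estimates (8) and (10) give $|h|\le\sigma^2\delta^2$ on $\{0\le t\le s_*\}$. Letting $\delta\to0$ shows that $h=0$ there. This proves Proposition 2, and with it Theorems B and A. ∎

## References

- [ABN] S. Alexakis, T. Balehowsky, A. Nachman, *Determining a Riemannian metric from minimal areas*, Adv. Math. 366 (2020), 107025.
- [BLST] L. Busch, T. Liimatainen, M. Salo, L. Tzou, *Generalized boundary rigidity and minimal surface transform*, arXiv:2510.23366.
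- [CFKKU] C. Cârstea, A. Feizmohammadi, Y. Kian, K. Krupchyk, G. Uhlmann, *The Calderón inverse problem for isotropic quasilinear conductivities*, Adv. Math. 391 (2021), 107956.
- [CLLTr] C. Cârstea, T. Liimatainen, Y.-H. Lin, W. Trad, *The conformal Poisson embedding method for the anisotropic Calderón problem with a potential*, arXiv:2610.13592.
- [CLLTz] C. Cârstea, M. Lassas, T. Liimatainen, L. Tzou, *Recovering a Riemannian manifold from minimal surface areas*, arXiv:2610.13405.
- [DKLS] D. Dos Santos Ferreira, Y. Kurylev, M. Lassas, M. Salo, *The Calderón problem in transversally anisotropic geometries*, J. Eur. Math. Soc. 18 (2016), 2579–2626.
- [FI] A. Fursikov, O. Imanuvilov, *Controllability of Evolution Equations*, Seoul National University, 1996.
- [FLL] A. Feizmohammadi, T. Liimatainen, Y.-H. Lin, *An inverse problem for a semilinear elliptic equation on conformally transversally anisotropic manifolds*, Ann. PDE 9 (2023), 12; arXiv:2112.08305.
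- [FO] A. Feizmohammadi, L. Oksanen, *An inverse problem for a semi-linear elliptic equation in Riemannian geometries*, J. Differential Equations 269 (2020), 4683–4719.
- [H] L. Hörmander, *Linear Partial Differential Operators*, Springer, 1963.
- [KLU] Y. Kurylev, M. Lassas, G. Uhlmann, *Inverse problems for Lorentzian manifolds and non-linear hyperbolic equations*, Invent. Math. 212 (2018), 781–857.
- [LLLS] M. Lassas, T. Liimatainen, Y.-H. Lin, M. Salo, *Inverse problems for elliptic equations with power type nonlinearities*, J. Math. Pures Appl. 145 (2021), 44–82.
- [LLS] M. Lassas, T. Liimatainen, M. Salo, *The Poisson embedding approach to the Calderón problem*, Math. Ann. 377 (2020), 19–67.
- [O1] OpenAI, *Smooth anisotropic uniqueness in the Calderón problem from one boundary patch*, preprint, September 2026, github.com/openai/math.
- [O2] OpenAI, *Determination of a metric and a unitary connection from one boundary patch*, preprint, October 2026, github.com/openai/math.
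- [SU] Z. Sun, G. Uhlmann, *Inverse problems in quasilinear anisotropic media*, Amer. J. Math. 119 (1997), 771–797.
- [UW] G. Uhlmann, Y. Wang, *The Calderón problem for near-Euclidean metrics*, arXiv:2606.26540.
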